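\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\pr}{\operatorname{pr}}

\title{Homological mirror symmetry for the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The purpose of this note is to prove a form of M.~Kontsevich's homological mirror conjecture \cite{Kon} for the Fargues--Fontaine curve $X=X_{E,F}$, which is attached in \cite{FF} to a local field $E$ and a perfectoid field $F$ of characteristic $p$.

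The problem of finding a mirror for this curve was raised by Y.~Lekili and D.~Treumann \cite{LT}. For $E=\F_p(\!(z)\!)$ and $F$ algebraically closed they obtained the positive part of the homogeneous coordinate ring of $X$ by counting triangles on a torus, with coefficients twisted by Frobenius and with the Novikov parameter set to $1$. After this specialization only some of the series of Floer theory converge, and Hamiltonian invariance is lost, so \cite{LT} stops short of an equivalence of categories. The case $E=\Q_p$, which is the one used in $p$-adic Hodge theory, is left aside there.

We obtain an equivalence for every $E$ and every algebraically closed $F$, with a different mirror. Let $\Ga\subset\R$ be the value group of $F$, and let $M$ be the quotient of the half-plane $x>0$, with the form $dx\wedge dy$, by the transformations
$$(x,y)\mapsto(x,y+\ga)\quad(\ga\in\Ga),\qquad (x,y)\mapsto(x/q,qy),$$
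where $q$ is the order of the residue field of $E$. This quotient is not Hausdorff, but the counts of polygons that define the Fukaya category of a torus (cf.\ \cite{PZ}) make sense for it. We prove that they all converge and that
$$D^b\Fuk(M)\simeq D^b(X)$$
(Theorem \ref{main}). The uniformizer of $E$, for example the prime $p$ itself, plays the role of the Novikov parameter. The field $F$ enters through $\Ga$, through its residue field, and through the infinite sums of intersection points that are allowed as Floer cochains.

For general $F$ our Lagrangians are closed curves made of horizontal and vertical segments. After adding direct summands the theorem also holds for some fields that are not algebraically closed, such as the tilt of $\Q_p(\mu_{p^\infty})$. For that field one can use smooth curves and the ordinary $p$-adic completion of the Floer complexes. As a consequence, the $p$-adic Galois representations of $\Q_p(\mu_{p^\infty})$ form a full subcategory of a derived Fukaya category.

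The proof follows the plan of M.~Kontsevich and Y.~Soibelman \cite{KS}: one transfers the products of a dg-category along a homotopy given by a gradient flow, and compares trees with discs as in \cite{FO}. We use step functions with values in period rings instead of differential forms. Then the transferred products are exactly the counts of polygons, and no limit has to be taken.

Throughout, $E$ is a non-archimedean local field with residue field $\F_q$ of characteristic $p$, and $\pi$ is a uniformizer. Compositions are written from left to right.

\section{Vector bundles on the Fargues--Fontaine curve}

\subsection{Series fields}
Let $k\supset\F_q$ be a perfect field and $\Ga\subset\R$ a non-zero subgroup with $p\Ga=\Ga$. The Hahn field $k(\!(T^\Ga)\!)$ consists of the series $\sum c_\ga T^\ga$ with well-ordered support. A {\it truncation} of a series is the sum of its terms with $\ga$ in some interval. By a {\it series field} we mean a closed perfect subfield $F\subset k(\!(T^\Ga)\!)$ which contains all monomials and is stable under truncation. The smallest one is the closure $F_0$ of the group algebra $k[\Ga]$.

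Every algebraically closed perfectoid field of characteristic $p$ is isomorphic to a series field. Indeed, by \cite{FKK} every algebraically maximal Kaplansky field of equal characteristic, in particular an algebraically closed one, has a truncation closed embedding into the Hahn field with the same residue field and value group, possibly twisted by a factor set. Here the factor set can be removed since $k^*$ is divisible. The image contains all monomials because it contains the leading terms of its elements.

From now on $F$ is a series field.

\subsection{Period rings}
Let $K=W_{\OO_E}(k)[1/\pi]$, with its Frobenius $\sigma$ and the valuation $v(\pi)=1$. (If $E$ has characteristic $p$, then $W_{\OO_E}(k)$ means $k[[\pi]]$.) We write elements of period rings as series over $K$, as is done in \cite{Ked}.

Let $\hat A$ be the ring of series $\sum_{\ga\ge0}a_\ga T^\ga$ with $a_\ga\in\OO_K$ such that $\{\ga:v(a_\ga)\le m\}$ is well-ordered for every $m$. It is $\pi$-adically complete and has no $\pi$-torsion, and $\hat A/\pi$ is the valuation ring of the Hahn field. Hence $\hat A=W_{\OO_E}(\hat A/\pi)$, the $T^\ga$ are Teichm\"uller elements, and the Frobenius is given by $\ph(aT^\ga)=\sigma(a)T^{q\ga}$. Set
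$$A=W_{\OO_E}(\OO_F)\subset\hat A,\qquad R=A[1/\pi,\ T^{-\ga}\ (\ga>0)].$$
For $x>0$ define a valuation on $R$ by
$$v_x\Bigl(\sum a_\ga T^\ga\Bigr)=\inf_\ga\,(v(a_\ga)+\ga x).$$
This is the usual Gauss valuation $\sum\pi^n[c_n]\mapsto\inf(n+xv(c_n))$. Indeed, for either definition the elements of $\hat A$ of valuation $\ge m$ are the sums $\sum_{n\ge0}\pi^nT^{\ga_n}b_n$ with $b_n\in\hat A$, $\ga_n\ge0$ and $n+\ga_nx\ge m$. So the completion $B$ of $R$ with respect to all the $v_x$ is the ring $B$ of \cite{FF}. If $F=F_0$, then $K[\Ga]$ is dense in $B$.

\begin{lem}\label{trunc}
The ring $R$ is stable under truncation.
\end{lem}

\begin{proof}
It suffices to consider $A$ and the intervals $[r,\infty)$. If $E$ has characteristic $p$, then $A=\OO_F[[\pi]]$ and the claim is clear. Otherwise, since truncation is $\OO_E$-linear, we may assume that $A=W(\OO_F)$. By continuity it is enough to show that the truncation of a Teichm\"uller element $[c]$ lies in $A+p^{n+1}\hat A$ for every $n$.

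Write $c=z^{p^n}$ and let $\tilde z\in\hat A$ be a lifting of $z$ with the same support $S$. Then $[c]\equiv\tilde z^{p^n}\bmod p^{n+1}$. Since $S$ is well-ordered, the set of $p^n$-tuples in $S$ with sum $\ge r$ has finitely many minimal elements for the product order (Dickson's lemma). Cut $S$ into intervals at the coordinates of these elements, and let $z=\sum z_i$, $\tilde z=\sum\tilde z_i$ be the corresponding finite decompositions. Then $z_i\in\OO_F$, and the truncation of $\tilde z^{p^n}$ is the sum of some of the terms
$$\binom{p^n}{m_1,m_2,\ldots}\prod_i\tilde z_i^{\,m_i}.$$
Let $p^e$ be the largest power of $p$ dividing all $m_i$. The multinomial coefficient is divisible by $p^{n-e}$, and $\prod\tilde z_i^{\,m_i}\equiv[\prod z_i^{m_i}]\bmod p^{e+1}$. So each term lies in $A+p^{n+1}\hat A$.
\end{proof}

\subsection{The curve}\label{curve}
By definition, $X=\operatorname{Proj}\bigoplus_{n\ge0}B^{\ph=\pi^n}$. We denote by $D^b(X)$ its bounded derived category of coherent sheaves. A finite free $B$-module $V$ with a bijective semilinear operator $\ph$ defines a vector bundle $\EE(V)$ on $X$. For $\la=d/r$ in lowest terms, $\OO(\la)$ corresponds to the module with a basis $e_0,\ldots,e_{r-1}$ and
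\begin{equation}\label{Ola}
\ph e_i=e_{i+1}\quad(i<r-1),\qquad \ph e_{r-1}=\pi^{-d}e_0.
\end{equation}
We use the following facts (see \cite[Ch.~6--8]{FF}, \cite{KL} and \cite[II.2]{FS}).

\smallskip
\noindent(a) The scheme $X$ is regular and noetherian of dimension one. Every vector bundle on $X$ is a quotient of a finite sum of bundles $\OO(n)$, $n\in\Z$.

\noindent(b) Vector bundles on $X$ and their cohomology are the same as on the adic quotient $Y/\ph^{\Z}$, where $R\Ga(Y,\OO)=B$. Thus pull-back to $Y$ identifies $R\Hom(\EE(V),\EE(V'))$ with $R\Ga(\ph^\Z,\Hom_B(V,V'))$.

\noindent(c) If $F$ is algebraically closed, then every vector bundle is a direct sum of bundles $\OO(\la)$. Moreover, $\operatorname{End}\OO(\la)$ is a central division algebra of dimension $r^2$ over $E$.

\smallskip
Let us restate (b) in terms of dg-categories. If $\mathcal A$ is a dg-category with an automorphism $\ph$ fixing the objects, let $\mathcal A^{h\ph}$ be its category of homotopy fixed points. Its morphisms are the sums $a+b\epsilon$, where $\deg\epsilon=1$, $\epsilon^2=0$, $\epsilon a=(-1)^{\deg a}\ph(a)\epsilon$, and $[\epsilon,\cdot]$ is added to the differential. If $\mathcal V$ is a category of modules $V$ as above with all $B$-linear maps, then by (b) $\mathcal V^{h\ph}$ is a dg-model for the full subcategory of $D^b(X)$ formed by the $\EE(V)$.

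\section{The Fukaya category of the mirror}

\subsection{Branes}\label{branes}
Let $\HH=\{(x,y):x>0\}$. The group $G=\Ga\rtimes\ph^\Z$ acts freely on $\HH$, preserving the area, by $\ga(x,y)=(x,y+\ga)$ and $\ph(x,y)=(x/q,qy)$. By an object on $M=\HH/G$ we mean a $G$-equivariant object on $\HH$. The projection to the circle $\R_{>0}/q^\Z$ plays the role of the torus fibration. (This affine circle is studied as an analogue of an elliptic curve in \cite{CC}.)

A {\it brane} $\bL$ consists of the following data:
\begin{itemize}
\item a $G$-set $J$ on which $\Ga$ acts freely with finitely many orbits;
\item a $K[\Ga]$-module $D=\bigoplus_{j\in J}D_j$ with a bijective semilinear operator $\ph$, where the $D_j$ are non-zero finite-dimensional $K$-spaces, $T^\ga D_j=D_{\ga j}$ and $\ph D_j=D_{\ph j}$;
\item real functions $y_j$ on $\R_{>0}$ and $K$-norms on each $D_j$, written as valuations $v_x$ for $x>0$, such that for $w\in D_j$
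\end{itemize}
\begin{equation}\label{val}
\begin{gathered}
v_x(w)=v_t(w)+\int_t^xy_j,\\
v_x(T^\ga w)=v_x(w)+\ga x,\qquad v_{x/q}(\ph w)=v_x(w).
\end{gathered}
\end{equation}
We consider two versions of the theory in parallel.

\smallskip
\noindent{\it Staircase branes.} Here $F$ is any series field and the $y_j$ are step functions. (Step functions are always right-continuous, with a locally finite set of jumps.)

\noindent{\it Smooth branes.} Here $F=F_0$, the group $\Ga$ is countable, and the $y_j$ are smooth.

\smallskip
The graph of $y_j$, completed by vertical segments at the jumps, is called a {\it sheet} of $\bL$. By \eqref{val} the group $G$ permutes the sheets, so they are the liftings of finitely many closed curves in $M$. The $D_j$ form a local system on these curves. If $k\ne\F_q$, its coefficients are twisted by $\sigma$, as in \cite{LT}. The first condition in \eqref{val} is a Bohr--Sommerfeld condition: the valuation of the holonomy is $\int y\,dx$.

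The module $D$ is finite free over $K[\Ga]$, and we set
$$\EE(\bL)=\EE(B\otimes_{K[\Ga]}D).$$
Elements of $D_R=R\otimes_{K[\Ga]}D$ are series $u=\sum_ju_j$ with $u_j\in D_j$, and we put $v_x(u)=\inf_jv_x(u_j)$. The completion of $D_R$ is $B\otimes D$. Choosing base points, we identify each $\Ga$-orbit in $J$ with $\Ga$. By Lemma \ref{trunc} we may truncate an element of $D_R$ in each orbit.

For example, take $J=\Ga$, and let $D_0$ have an orthogonal basis \eqref{Ola} with
$$v_x(e_i)=-\la\,(i+\log_qx).$$
This is a smooth brane $\bL(\la)$, its sheets are the hyperbolas $y=\ga-\la/(x\log q)$, and $\EE(\bL(\la))=\OO(\la)$. In the staircase version we replace $\log_qx$ by its piecewise linear interpolation at the points $q^n/(q-1)$, $n\in\Z$.

Two branes $\bL,\bL'$ define a brane $\Hom(\bL,\bL')$ with the module $\Hom_{K[\Ga]}(D,D')$. Its index set is $(J\times J')/\Ga$. To $(j,j')$ there correspond the function $y'_{j'}-y_j$ and the space $\Hom_K(D_j,D'_{j'})$ with the operator norms.

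\subsection{Floer complexes}\label{floer}
A sequence of branes $\bL_0,\ldots,\bL_n$ is called {\it transversal} if none of the functions of $\Hom(\bL_i,\bL_l)$, $i<l$, is constant, and the following holds. In the staircase version, no two of the branes jump at the same $x$. In the smooth version, sheets of different branes meet transversally, and sheets of three different branes never have a common point.

Let $(\bL,\bL')$ be a transversal pair, and let $\bN=\Hom(\bL,\bL')$ have the module $N=\bigoplus N_j$ and the functions $y_j$. A {\it crossing} is a pair $P=(j,t)$ such that $y_j$ changes sign at $t$, the value $0$ being counted as positive. It has degree $0$ if the sign changes from $-$ to $+$, and degree $1$ otherwise. Thus crossings are intersection points of sheets, modulo $\Ga$. Overlapping horizontal segments, which cannot be avoided if $\Ga=\R$, are treated as if the sheet of $\bL'$ lay slightly higher.

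Consider the finitely supported families $a(t)\in N_R$, $1\le t<q$, such that $a(t)_j=0$ unless $(j,t)$ is a crossing. We define $CF(\bL,\bL')$ to be the completion of this space with respect to $\min_tv_t(a(t))$. It is a vector space over $E$, concentrated in degrees $0$ and $1$. For $F=F_0$ it is just the completed direct sum of the spaces $N_j$ over the intersection points in $M$.

We extend each $a\in CF(\bL,\bL')$ to all $t>0$ by $a(t/q)=\ph a(t)$. For $P=(j,t)$ we write $a_P=a(t)_j$ and $v(a_P)=v_t(a_P)$. The numbers $v(a_P)$ are bounded below. Moreover, the description of $R$ gives:

\smallskip
\noindent$(*)$ the crossings over a compact interval with $v(a_P)\le m$ have finitely many abscissae, and their indices form a well-ordered subset of each $\Ga$-orbit.

\smallskip
All our convergence statements rest on the following estimate.

\begin{lem}\label{area}
There are constants $\kappa>0$ and $C$ such that for all $j$ and all $0<a<b$
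$$\int_a^b|y_j|\,dx\ge\kappa\log(b/a)-C.$$
\end{lem}

\begin{proof}
Up to additive constants there are finitely many functions $y_j$. Choose a compact interval $I$ in whose interior none of them is constant. Then the integrals $\int_I|y_j|$ have a positive lower bound. Since $\ph$ preserves the area and permutes the sheets, the same bound holds over each $q^nI$. Finally, choose $r$ such that the intervals $q^{rn}I$ are disjoint. The interval $[a,b]$ contains at least $\log(b/a)/(r\log q)-2$ of them.
\end{proof}

\subsection{Fukaya products}\label{products}
Let $\bL_0,\ldots,\bL_n$ be transversal. Choose a sheet $L_i$ of each $\bL_i$, and denote its function by $y_i$. In the staircase version we put these sheets in general position over any given compact interval: we raise $L_i$ by $i\varepsilon$ for a small $\varepsilon>0$, and tilt the vertical segments into steep {\it ramps} lying over disjoint small intervals. In both versions we then have graphs of continuous functions, which meet exactly at the crossings and have no triple points.

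A {\it polygon} $\Delta$ is an embedded disc whose boundary runs clockwise along $L_0$ from $P_0$ to $P_1$, along $L_1$ from $P_1$ to $P_2$, \dots, along $L_n$ from $P_n$ to $P_0$, with convex corners at the $P_i$. These are the discs counted in the Fukaya category of a surface \cite[\S13]{S1}.

The direction of the boundary makes one full turn, and it passes through the vertical only at the $P_i$, always clockwise. So this happens exactly twice, and $\Delta$ is the region between an upper and a lower path which join its leftmost vertex to its rightmost one. (The same argument shows that allowing immersed discs would add nothing.) Convexity means that a vertex $P_i$, $i\ge1$, has degree $0$ if it is one of these two extreme vertices and degree $1$ otherwise, while for $P_0$ it is the other way round.

Let $s(\Delta)$ be the number of vertices of degree $1$ on the upper path, its left end excluded. For $a_i\in CF(\bL_{i-1},\bL_i)$ we set
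\begin{equation}\label{mn}
m_n(a_1,\ldots,a_n)_{P_0}=\sum_\Delta(-1)^{s(\Delta)}\,a_{1,P_1}\cdots a_{n,P_n}.
\end{equation}
The sum is over all polygons with given $L_0$, $L_n$, $P_0$ and arbitrary $L_1,\ldots,L_{n-1}$. Up to orientation conventions the sign is that of \cite[\S7]{S2}.

Let $t_i$ be the abscissa of $P_i$. By \eqref{val},
\begin{equation}\label{energy}
\begin{split}
v_{t_0}(a_{1,P_1}\cdots a_{n,P_n})&\ge\sum_{i=1}^n\Bigl(v(a_{i,P_i})+\int_{t_i}^{t_0}(y_i-y_{i-1})\Bigr)\\
&=\sum_{i=1}^nv(a_{i,P_i})+\operatorname{Area}(\Delta),
\end{split}
\end{equation}
with equality for local systems of rank one. (For staircases the area is measured on the original curves.) So the usual weight $\pi^{\operatorname{Area}(\Delta)}$ is already contained in the holonomy. This is why no fractional powers of $\pi$ are needed.

The series \eqref{mn} converges. Indeed, consider the terms of valuation $\le m$. By \eqref{energy} their areas and the numbers $v(a_{i,P_i})$ are bounded. Vertical lines through the vertices cut $\Delta$ into at most $n$ pieces, each lying between two sheets. So by Lemma \ref{area} all vertices lie over a fixed compact interval. Now $(*)$ leaves finitely many terms, since an element of $\Ga$ is a sum of elements of $n$ given well-ordered sets in only finitely many ways.

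\subsection{The mirror theorem}
Recall from \cite{KS} that an {\it $A_\infty$-pre-category} has morphisms and products only for transversal sequences, where they satisfy the $A_\infty$-axioms. We write these in the form
$$\sum(-1)^{\deg a_1+\cdots+\deg a_i-i}\,m(a_1,\ldots,a_i,m(a_{i+1},\ldots,a_l),a_{l+1},\ldots,a_n)=0.$$
One also requires the extension property: given an object $\bL$ and finitely many transversal sequences $\Sigma$, there are quasi-isomorphisms $\bL_-\to\bL\to\bL_+$ such that all $(\bL_-,\Sigma,\bL_+)$ are transversal.

By \cite{Ef} an essentially small $A_\infty$-pre-category over a field is quasi-equivalent to an $A_\infty$-category, which is unique up to quasi-equivalence. We denote the triangulated envelope of the latter by $D^b$, and the idempotent completion of $D^b$ by $D^\pi$.

\begin{thm}\label{main}
Let $E$ be any non-archimedean local field and $F$ any series field.

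\noindent{\rm(i)} Staircase branes with the products \eqref{mn} form an $E$-linear $A_\infty$-pre-category $\Fuk(M)$. The assignment $\bL\mapsto\EE(\bL)$ extends to a quasi-equivalence of $\Fuk(M)$ with the full dg-subcategory of $D^b(X)$ formed by these bundles.

\noindent{\rm(ii)} This functor induces an equivalence $D^\pi\Fuk(M)\simeq D^b(X)$. If $F$ is algebraically closed, then already $D^b\Fuk(M)\simeq D^b(X)$.

\noindent If $F=F_0$ and $\Ga$ is countable, the same holds for smooth branes.
\end{thm}

\section{Comparison with Fukaya products}

\subsection{Step functions}
Let $\bN$ be a brane with the module $N$. Consider step functions $c:\R_{>0}\to N_R$, and locally finite formal sums $\mu=\sum_t\mu(t)\delta_t$ with $\mu(t)\in N_R$. For a compact interval $I$ put
$$v_I(c)=\inf_{x\in I}v_x(c(x)),\qquad v_I(\mu)=\inf_{t\in I}v_t(\mu(t)).$$
Let $S^0$ and $S^1$ be the completions of these two spaces with respect to all the $v_I$. We have a continuous differential
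$$\partial c=\sum_t(c(t)-c(t-))\,\delta_t.$$
Elements of $S^0$ and $S^1$ are determined by their components $c_j$, $\mu_j$ with values in $N_j$. By continuity,
\begin{equation}\label{tele}
c_j(b)-c_j(a)=\sum_{a<t\le b}(\partial c)_j(t).
\end{equation}

For the branes $\bN=\Hom(\bL,\bL')$ we define products by
\begin{equation}\label{cup}
(cc')(x)=c(x)c'(x),\quad(c\mu)(t)=c(t-)\mu(t),\quad(\mu c)(t)=\mu(t)c(t).
\end{equation}
They are continuous and associative, and they satisfy the Leibniz rule. So we get a dg-category $\mathcal S$ whose objects are the branes. Frobenius acts on it by $(\ph c)(x/q)=\ph(c(x))$, and similarly on $S^1$. Let $\mathcal C\subset\mathcal S$ be the dg-subcategory of $\ph$-invariant morphisms.

\begin{prop}\label{dg}
The dg-category $\mathcal C$ is quasi-equivalent to the full dg-subcategory of $D^b(X)$ formed by the bundles $\EE(\bL)$.
\end{prop}

\begin{proof}
Let us show that the sequence
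\begin{equation}\label{res}
0\to B\otimes N\to S^0\stackrel{\partial}{\to}S^1\to0
\end{equation}
is exact. For $u\in N_R$ let $u_+$ and $u_-$ be its truncations to $\ga\ge0$ and $\ga<0$. By \eqref{val}, for $t\le x$ in a compact interval $I$ we have, component by component,
\begin{equation}\label{pm}
v_x(u_+)\ge v_t(u_+)-C_I,\qquad v_t(u_-)\ge v_x(u_-)-C_I,
\end{equation}
where $C_I$ does not depend on $u$.

Assume that $\partial c$ vanishes on $I=[a,b]$. Then all $c_j$ are constant on $I$ by \eqref{tele}. Choose a step function $c'$ with $v_I(c-c')\ge m$. By \eqref{pm} the constant $u=c'(a)_++c'(b)_-$ satisfies $v_I(c-u)\ge m-C_I$. Thus $c$ is a limit of constants on $I$. This proves exactness in the middle.

Given $\mu\in S^1$, let $\mu_n$ be its part over $[q^n,q^{n+1})$. By \eqref{pm} the rule
$$u\delta_t\mapsto u_+1_{[t,\infty)}-u_-1_{(0,t)}$$
is continuous on sums supported in this interval, so it gives $c_n\in S^0$ with $\partial c_n=\mu_n$. By the previous paragraph we can subtract constants from the $c_n$ so that $c_n\to0$ as $|n|\to\infty$. Then $\partial\sum c_n=\mu$, and \eqref{res} is exact.

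Next, $S^i$ is the product of its parts over the intervals $[q^n,q^{n+1})$, and $\ph$ shifts the factors. Hence $\ph-1$ is surjective on $S^i$. So if $\mathcal V$ is the category of the modules $B\otimes D$, both inclusions
$$\mathcal V^{h\ph}\to\mathcal S^{h\ph}\leftarrow\mathcal C$$
are quasi-equivalences. It remains to apply \ref{curve}(b).
\end{proof}

\subsection{The homotopy operator}
Let $\bN=\Hom(\bL,\bL')$ for a transversal pair, and fix an index $j$. We identify the crossings $(j,t)$ with points $t\in\R_{>0}$; their degrees alternate.

Let a point $t$ flow to the right where the sign of $y_j$ is $+$, and to the left where it is $-$. By convention a crossing of degree $0$ flows to the left, and a crossing of degree $1$ stays fixed. The point arrives at $Q(t)$, which is either a crossing of degree $1$ or one of the ends $0,\infty$. For a crossing $P$ of degree $0$ let $Q_-<P<Q_+$ be the neighbouring crossings or ends. For $w\in N_j$, and for crossings $P$ and $Q$ of degrees $0$ and $1$, we set
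\begin{align*}
&\iota(wP)=w1_{[Q_-,Q_+)},&&\iota(wQ)=w\delta_Q,\\
&\pr(c)_P=c_j(P),&&\pr(w\delta_t)=wQ(t),
\end{align*}
$$h(w\delta_t)=\begin{cases}w1_{[t,Q(t))},&Q(t)\ge t,\\-w1_{[Q(t),t)},&Q(t)<t.\end{cases}$$
Here $wQ(t)=0$ if $Q(t)$ is an end, and $h=0$ in degree $0$.

\begin{lem}\label{contr}
These formulas define $E$-linear maps $\iota:CF(\bL,\bL')\to\mathcal C(\bL,\bL')$, $\pr:\mathcal C(\bL,\bL')\to CF(\bL,\bL')$ and an operator $h$ on $\mathcal C(\bL,\bL')$, such that
$$\pr\circ\,\iota=1,\qquad \partial\circ h+h\circ\partial=1-\iota\circ\pr.$$
In particular, $\iota$ and $\pr$ are quasi-isomorphisms for the differential $m'_1=\pr\circ\,\partial\circ\iota$.
\end{lem}

\begin{proof}
First apply the formulas to an element $u\in N_R$ placed at one point $t$, or to $u1_{[a,b)}$. We claim that the result is a step function or a locally finite sum with values in $N_R$. For staircases, each value of the result is obtained by keeping those components of $u$ for which $y_j$ has prescribed signs on certain intervals. Since $y_{\ga j}=y_j+\ga$, this is a truncation in each orbit, and it lies in $N_R$ by Lemma \ref{trunc}. The result can jump, or be supported, only at $t$ and at the jumps of $\bN$. For smooth branes $N$ is dense in $N_R$, so it is enough to take $u\in N_j$, and then the claim is clear.

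Our maps move a coefficient from $t$ to $x$ only in the direction of the flow. By \eqref{val} and Lemma \ref{area} this increases its valuation by
$$\Bigl|\int_t^x|y_j|\Bigr|\ge\kappa\,|\log(x/t)|-C.$$
Hence the maps extend by continuity to elements supported over $[q^n,q^{n+1})$. The valuations of a $\ph$-invariant element are bounded below on the whole half-line, so the images of its parts over these intervals tend to zero as $|n|\to\infty$. Thus the maps are well defined, and they commute with $\ph$.

The identities can be checked for each $j$ separately. The first is clear, and so is $\partial h(\delta_t)=\delta_t-\delta_{Q(t)}$. Let $c$ have degree $0$. If $x\in[Q_-,Q_+)$ for some $P$, then $h(\partial c)_j(x)=c_j(x)-c_j(P)$ by \eqref{tele}, as required. Otherwise the flow reaches $x$ from one of the ends, and we have to show that $c_j(t)\to0$ as $t$ tends to this end. This holds because $v_t(c_j(t))$ is bounded below, while $v_x(c_j(t))\ge v_t(c_j(t))+\kappa|\log(x/t)|-C$.
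\end{proof}

\subsection{Trees and polygons}
We apply the homotopy transfer theorem (\cite[\S6.4]{KS}, \cite{Ma}) to a transversal sequence $\bL_0,\ldots,\bL_n$. Put $\iota_1=\iota$, and for $n\ge2$ and homogeneous $a_i$ define inductively
$$\rho_n(a_1,\ldots,a_n)=\sum_{0<i<n}(-1)^{\deg\iota_i(a_1,\ldots,a_i)}\,\iota_i(a_1,\ldots,a_i)\,\iota_{n-i}(a_{i+1},\ldots,a_n),$$
$$\iota_n=-h\circ\rho_n,\qquad m'_n=\pr\circ\,\rho_n.$$
The transfer theorem says that the $m'_n$ satisfy the $A_\infty$-axioms and that the $\iota_n$ form an $A_\infty$-functor to $\mathcal C$. Here $\mathcal C$ has the operations $\partial$ and $(a,b)\mapsto(-1)^{\deg a}ab$.

\begin{prop}\label{poly}
One has $m'_n=m_n$ for all $n\ge1$. In particular, the series \eqref{mn} define an element of $CF(\bL_0,\bL_n)$.
\end{prop}

\begin{proof}
We first treat continuous sheets, and return to staircases in Step 4. As before, $P_i$ is a crossing of $L_{i-1}$ and $L_i$ with abscissa $t_i$.

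\smallskip
\noindent{\it Step 1.} A {\it wedge at $x$} with vertices $P_1,\ldots,P_n$ is a region bounded by the vertical line over $x$ and by two paths. The paths start at a vertex $P_e$ of degree $0$ and run monotonically to this line without meeting again, one along $L_{e-1},\ldots,L_0$ and the other along $L_e,\ldots,L_n$. All the other vertices must have degree $1$. Note that the path ending on $L_n$ is the upper one if the wedge lies to the left of the line, and the lower one otherwise. Let $s(W)$ be the number of vertices of degree $1$ on the upper path of a wedge $W$.

We claim that if $\iota_n(a_1,\ldots,a_n)$ has degree $0$, then its component at $(L_0,L_n)$ is given for generic $x$ by
\begin{equation}\label{wedge}
\iota_n(a_1,\ldots,a_n)(x)=\sum_{W}(-1)^{s(W)}a_{1,P_1}\cdots a_{n,P_n},
\end{equation}
where $W$ runs through the wedges at $x$. The estimate \eqref{energy} holds for wedges too. So, locally uniformly in $x$, only finitely many terms have valuation $\le m$. Hence we may take one-sided limits and compute term by term.

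For $n=1$ the claim is the definition of $\iota$. For $n\ge2$ the values of $\iota_n$ have degree $0$, so the part of $\rho_n$ of degree $1$ is
\begin{equation}\label{two}
\iota_{n-1}(a_1,\ldots,a_{n-1})\,\iota(a_n)-\iota(a_1)\,\iota_{n-1}(a_2,\ldots,a_n).
\end{equation}
Here the first term is present if $\deg a_n=1$ and the second if $\deg a_1=1$. By induction, a summand of the first term is a wedge at $t_n-$, multiplied by $\delta_{t_n}$.

Suppose that this wedge lies to the left of $t_n$. Then $P_n$ is on its upper path. It is strictly above $L_0$, as there are no triple points. So the flow of the pair $(L_0,L_n)$ moves $t_n$ to the right, up to the next intersection of $L_n$ with $L_0$, if there is one. The points $x$ passed on the way are exactly those to which the wedge can be prolonged along $L_0$ and $L_n$. The operator $-h$ gives the characteristic function of this interval with the sign $-1$.

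If the wedge lies to the right, the flow goes to the left, $P_n$ is on the lower path and the sign is $+1$. In the second term of \eqref{two} the new vertex $P_1$ is on the other path, and the signs are opposite. So in all four cases the sign is $-1$ exactly when the new vertex is on the upper path.

Every wedge with $n$ vertices is obtained once in this way, the new vertex being the one of $P_1,P_n$ that is nearer to the line. If $t_1=t_n$, the one-sided limits in \eqref{cup} admit exactly one of the two choices. This proves \eqref{wedge}.

\smallskip
\noindent{\it Step 2.} Let us apply $\pr$ instead of $-h$ to \eqref{two}. Then the wedge is prolonged until it closes up at a crossing $P_0$ of degree $1$, and it contributes nothing if it never closes. So we obtain each polygon with $\deg P_0=1$ once. Compared with $-h$, the sign is reversed exactly when the flow goes to the right, that is, when $P_0$ is the right end of the polygon. Hence the sign is $(-1)^{s(\Delta)}$. For $n=1$ we have $m'_1(wP)=wQ_--wQ_+$, which also agrees with \eqref{mn}.

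\smallskip
\noindent{\it Step 3.} Let $\deg P_0=0$. The coefficient of $P_0$ in $m'_n$ is the value of $\rho_n$ at $t_0$. By \eqref{wedge} it is a sum over $0<i<n$ and over pairs of wedges at $t_0+$, with vertices $P_1,\ldots,P_i$ and $P_{i+1},\ldots,P_n$. Since $y_i(t_0)\ne y_0(t_0)=y_n(t_0)$, the differences $y_i-y_0$ and $y_n-y_i$ have opposite signs at $t_0$. So the two wedges lie on opposite sides of the line. They form a polygon $\Delta$ with a non-extreme vertex $P_0$, and the product of their signs is $(-1)^{s(\Delta)}$. Conversely, every such polygon is cut into two wedges by the vertical line through $P_0$; a vertex lying on this line opposite to $P_0$ goes to the left wedge. This gives \eqref{mn}.

\smallskip
\noindent{\it Step 4.} For staircases, the above argument applies to the sheets in general position from \ref{products}. We have to check that shrinking the ramps back to vertical segments does not affect the computation. Over a ramp of $L_i$ all the other sheets are horizontal. If the ramp descends, its crossings with earlier sheets have degree $1$ and those with later sheets have degree $0$. If it ascends, the degrees are opposite.

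The function attached to a wedge on $L_i,\ldots,L_l$ jumps only at crossings of degree $1$ between these sheets. It is evaluated at a crossing of degree $1$ of $(L_{i-1},L_i)$ or of $(L_l,L_{l+1})$, or at a crossing of degree $0$ of $(L_0,L_n)$; in the last case exactly one of $L_0,L_n$ belongs to the wedge. By the rule for degrees, a jump and the point of evaluation never lie over the same ramp.

Similarly, if a crossing $P_1$ or $P_n$ of degree $1$ lies over a ramp, then $(L_0,L_n)$ has no crossing of degree $0$ over this ramp. So all points under this ramp flow to the same place. Therefore every step gives the same result before and after shrinking.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We still need enough transversal branes.

\begin{lem}\label{move}
Given a brane $\bL$ and finitely many transversal sequences, one can change the functions $y_j$ and the valuations of $\bL$, keeping $J$ and $D$, so that the sequences remain transversal when the new brane is added at either end.
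\end{lem}

\begin{proof}
For staircases, choose two points of $[1,q)$ at which none of the given branes jumps, and let $Z$ be the union of their $q^\Z$-orbits. Replace each function $x\mapsto v_x(w)$ by its piecewise linear interpolation at $Z$. Then add to all of them a large multiple of a non-constant continuous function on $\R_{>0}/q^\Z$ which is linear between the points of $Z$. The conditions \eqref{val} are preserved. Now every $y_j$ has jumps, and all of them lie in $Z$.

For smooth branes, choose an immersion $(\psi_1,\psi_2):\R_{>0}/q^\Z\to\R^2$ and add $\alpha\psi_1(x)+\beta\psi_2(x)$ to $v_x$. There are countably many sheets and crossings. So by Sard's theorem, for almost all $(\alpha,\beta)$ the new sheets are transversal to the given ones and miss their crossings. Each difference of two functions is constant for at most one pair $(\alpha,\beta)$.
\end{proof}

By Lemma \ref{contr} and Proposition \ref{poly} the products \eqref{mn} satisfy the $A_\infty$-axioms, and $(\iota_n)$ is an $A_\infty$-functor to $\mathcal C$ which is a quasi-isomorphism on all Floer complexes. A modification $\bL'$ of $\bL$ from Lemma \ref{move} changes the valuations by a bounded amount, so the identity of $D$ is an isomorphism between $\bL$ and $\bL'$ in $\mathcal C$. If the pair is transversal, its image under $\pr$ is therefore a quasi-isomorphism in $\Fuk(M)$. Applying the lemma twice we get the extension property. The same lemma and the Yoneda lemma show that $\iota$ takes quasi-isomorphisms to quasi-isomorphisms. Together with Proposition \ref{dg} this proves (i).

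The category $D^b(X)$ is generated by vector bundles, and all $\OO(\la)$ come from branes. So if $F$ is algebraically closed, (ii) follows from \ref{curve}(c). In general, by \ref{curve}(a) a vector bundle $\EE$ fits into an exact sequence
$$0\to\EE'\to\EE_1\to\EE_0\to\EE\to0,$$
where $\EE_0$ and $\EE_1$ are sums of bundles $\OO(n)$. Since $\dim X=1$, we have $\Ext^2(\EE,\EE')=0$. Hence $\EE$ is a direct summand of the cone of $\EE_1\to\EE_0$. \qed

\section{Some examples}

\subsection{Theta functions}
Consider the staircases $\bL(0)$ and $\bL(1)$ of \ref{branes}. The first is horizontal, and the sheet of the second with index $\ga$ jumps from $\ga-q$ to $\ga-1$ at $x=1/(q-1)$. So $CF(\bL(0),\bL(1))$ lies in degree $0$ and consists of the series $a\in R$ with exponents in $[1,q)$. The isomorphism with $H^0(X,\OO(1))=B^{\ph=\pi}$ is
$$\iota(a)=\sum_{n\in\Z}\pi^{-n}\ph^n(a).$$
Thus a single intersection point corresponds to the familiar period $\sum_n\pi^{-n}T^{q^n\ga}$, which takes the place of a theta function. In the same way $CF(\bL(0),\bL(-1))$ lies in degree $1$, and it identifies $H^1(X,\OO(-1))$ with the space of series in $R$ with exponents in $[-q,-1)$.

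\subsection{Endomorphisms}
In \cite{LT} a limit of Floer groups of a circle with its Hamiltonian translates gives the dense subring $\F_p[z^{\pm1}]$ of $\F_p(\!(z)\!)$, and a dense subring of a division algebra is expected for rational slopes. On $M$ a single translate gives the whole algebra, in either characteristic.

\begin{cor}
Let $F$ be algebraically closed, let $\la=d/r$ be in lowest terms, and let $\bL'$ be a transversal modification of $\bL(\la)$ as in Lemma \ref{move}. Then $HF^0(\bL(\la),\bL')$, with the product given by triangles between such modifications, is the central division algebra $\operatorname{End}\OO(\la)$ of dimension $r^2$ over $E$. For $\la\in\Z$ it is $E$ itself.
\end{cor}

This follows from Theorem \ref{main} and \ref{curve}(c).

\subsection{Galois representations}
Let $E=\Q_p$, $k=\F_p$, $\Ga=\Z[1/p]$ and $F=F_0$. Then $G$ is the Baumslag--Solitar group $\langle a,b\mid bab^{-1}=a^p\rangle$, the coefficients are not twisted, and $F$ is the tilt of the completion of $\Q_p(\mu_{p^\infty})$. Semistable bundles of slope $0$ on $X$ are equivalent to continuous finite-dimensional $\Q_p$-representations of the absolute Galois group of $F$ (\cite[Ch.~9]{FF}, \cite{KL}). Tilting preserves this group, so we obtain the following.

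\begin{cor}
The category of continuous finite-dimensional $\Q_p$-representations of $\operatorname{Gal}(\overline{\Q}_p/\Q_p(\mu_{p^\infty}))$ embeds fully faithfully into $D^\pi\Fuk(\HH/G)$, where $G$ is the above Baumslag--Solitar group and the branes are smooth.
\end{cor}

\end{document}
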